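\documentclass[11pt,letterpaper]{article}
\usepackage{mathpazo,amsmath,amssymb,amsthm,fullpage,float}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\map}{\mathcal{M}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\cro}{\mathrm{cr}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPTIME}{\mathsf{BPTIME}}
\newcommand{\opT}{\mathsf{T}}
\newcommand{\opL}{\mathsf{L}}
\newcommand{\opD}{\mathsf{D}}
\newcommand{\opE}{\mathsf{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\title{Survivable Network Design with Group-Connectivity:\\ The Optimal Exponent of $k$}
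\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the group edge-connectivity survivable network design problem (Group EC-SNDP), we are given an undirected $n$-vertex graph with edge costs and $q$ pairs of vertex sets. We seek a cheapest subgraph that joins each pair by a prescribed number, at most $k$, of edge-disjoint paths. The best approximation ratio known is $O(k^2\log k\log^6 n\,(k\log n+\log q))$ [Chen, Laekhanukit, Liao, and Zhang, FOCS'22], while the known hardness in terms of $k$ is $k^{1/5-\eps}$.

This paper determines the exponent of $k$. We give an $O(\log^3 n\,(k\log n+\log q))$-approximation algorithm, which rounds the standard LP by buying pieces of random walks. We then show that, for all constants $\eps>0$ and $C$, no $k^{1-\eps}\log^C n$-approximation algorithm exists unless $\NP\subseteq\BPTIME(n^{O(\log\log n)})$, and that the LP has integrality gap $\Omega(k/\log^2 k)$. Both lower bounds hold for single-source instances with $q\le n$.
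\end{abstract}

\section{Introduction}

In the {\em group edge-connectivity survivable network design problem} (Group EC-SNDP), the input is an undirected graph $G=(V,E)$ with costs $c:E\to\mathbb{R}_{\ge0}$ and $q$ {\em demand-pairs} $(S_1,T_1),\ldots,(S_q,T_q)$ of disjoint vertex sets, with requirements $k_1,\ldots,k_q$. A subgraph is feasible if it contains $k_i$ edge-disjoint paths from $S_i$ to $T_i$ for every $i$, and we want one of minimum cost. We write $n=|V|$ and $k=\max_i k_i$. The single-source case, in which every $S_i$ consists of the same root vertex and every $k_i$ equals $k$, is the {\em $k$-edge-connected group Steiner tree} problem ($k$-EC-GST).

If all the sets are singletons, then Jain's algorithm \cite{Jain01} achieves ratio $2$ for every $k$. For general sets, the first true approximation algorithm for all $k$ is due to Chen, Laekhanukit, Liao, and Zhang \cite{CLLZ22}. Its ratio is $O(k^2\log k\log^6 n\,(k\log n+\log q))$, which is cubic in $k$, and to our knowledge it has not been improved. They left the right dependence on $k$ open. In particular, they asked whether there is a $k^{1-\eps}\polylog(n)$-approximation algorithm, or else a hardness factor of $k^{1+\eps}$.

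We show that neither is the case: the right exponent of $k$ is exactly one.

\subsection{Related Work}

For $k=1$, the single-source problem is the group Steiner tree problem. Garg, Konjevod, and Ravi \cite{GKR00} gave the first polylogarithmic approximation, and Halperin and Krauthgamer \cite{HK03} proved $\log^{2-\eps}n$-hardness. Very recent preprints give ratio $O(\log n\log q)$ for this problem \cite{HY26}, and ratio $O(\log^3 q)$ for general demand-pairs with $k=1$ \cite{BN26}. For $k=1$ these ratios are better than ours.

For higher connectivity, the single-source case with $k=2$ was studied in \cite{KKN12,GKR10}. Chalermsook, Grandoni, and Laekhanukit \cite{CGL15} used R\"acke's tree-embedding \cite{Rac08} to obtain a bicriteria algorithm that loses a factor $O(\log n)$ in the connectivity, and \cite{CLLZ22} removed this loss. Chekuri and Jain \cite{CJ24} adapted the method of \cite{CLLZ22} to the {\em bulk-robust} model, in which the sets of edges that may fail are listed explicitly.

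On the negative side, a hardness factor of $k^{1/5-\eps}$ follows from \cite{CGL15,Lae14,Man19}, as noted in \cite{CLLZ22}. Liao, Chen, Laekhanukit, and Zhang \cite{LCLZ22} proved $\Omega(q/\log q)$-hardness for $k$-EC-GST when $k$ is large.

\subsection{Result and Contribution}

Our first result improves the ratio of \cite{CLLZ22} by a factor of $k^2\log k\log^3 n$.

\begin{theorem}[Main Result]\label{thm:main}
There is a randomized $O(\log^3 n\,(k\log n+\log q))$-approximation algorithm for Group EC-SNDP. It runs in expected polynomial time and always returns a feasible solution, and the ratio bounds its expected cost against the optimum of the standard LP. In particular, the ratio is $O(k\log^4 n)$ when $q\le n^{O(k)}$.
\end{theorem}

The exponent of $k$ cannot be lowered, even at the price of further logarithmic factors.

\begin{theorem}[Hardness]\label{thm:hard}
Fix $0<\eps<1$ and $C\ge1$, and consider $k$-EC-GST with $q\le n$. Unless $\NP\subseteq\BPTIME(n^{O(\log\log n)})$, no randomized polynomial-time algorithm achieves ratio $k^{1-\eps}\log^C n$. Unless $\NP\subseteq\BPTIME(n^{\polylog(n)})$, none achieves ratio $k^{1-\eps}2^{\log^{1-\eps}n}$.
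\end{theorem}

Relative to the LP, Theorem~\ref{thm:main} is unconditionally tight up to polylogarithmic factors.

\begin{theorem}[Integrality Gap]\label{thm:gap}
For infinitely many $k$, there is an instance of $k$-EC-GST with $n=O(k^2)$ and $q\le k$ on which the standard LP has integrality gap $\Omega(k/\log^2 k)$.
\end{theorem}

Theorem~\ref{thm:main} comes from a rounding procedure that knows neither the demands nor the failures, and whose cost does not depend on the number of failures.

\begin{definition}
A {\em fault-demand} is a triple $(A,B,F)$, where $A,B\subseteq V$ are disjoint and $F$ is a set of edges with both endpoints in $A\cup B$. A vector $x\in[0,1]^E$ {\em supports} it if $x(\delta(X)\setminus F)\ge1$ whenever $A\subseteq X\subseteq V\setminus B$. An edge-set $H$ {\em covers} it if $H\setminus F$ contains a path from $A$ to $B$.
\end{definition}

\begin{theorem}[Fault-Oblivious Rounding]\label{thm:round}
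Given $G$, $c$ and $x\in[0,1]^E$, one can sample in polynomial time a set $H\subseteq E$ of expected cost $O(\log^3 n)\sum_e c_ex_e$ such that each fault-demand supported by $x$ is covered by $H$ with probability at least $1/2$.
\end{theorem}

The same procedure handles the bulk-robust model. Here we are given $q$ triples $(S_i,T_i,F_i)$ with $F_i\subseteq E$ and $|F_i|\le k$, and $H\setminus F_i$ must connect $S_i$ to $T_i$ for every $i$.

\begin{corollary}\label{cor:bulk}
The bulk-robust problem has a randomized $O((k+\log q)\log^3 n)$-approximation algorithm that runs in expected polynomial time.
\end{corollary}

This improves the group-connectivity bound of \cite{CJ24} by a factor of at least $k^3\log^3 n$.

\section{Technique: Overview and Intuition}

As in \cite{CLLZ22}, we prove feasibility by a union bound over the sets $F$ of fewer than $k$ failed edges, which accounts for the factor $k\log n+\log q$. The algorithm of \cite{CLLZ22} loses two more factors of $k$ because its tree-embedding must avoid $F$. It lowers the large capacities by a factor of about $k$, and it samples $O(k\log n)$ trees so that one of them is good for each $F$.

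We make no attempt to avoid $F$. In a fault-demand, the endpoints of the failed edges lie in $A\cup B$. So a passage from $A$ to $B$ with no intermediate visit to $A\cup B$ is either a single edge of $F$ or is disjoint from $F$. We call a passage of the second kind a {\em crossing}. A walk that contains a crossing is useful no matter how many failed edges it uses elsewhere.

A stationary random walk makes crossings at a rate given by an effective conductance (see \cite{DS84}). Conductance can be far below the maximum flow when the flow paths are long, so we add the edges of a shallow tree as shortcuts. Every flow then becomes a combination of short tree paths and short fundamental cycles. (Fundamental cycles were used for point-to-point survivability in \cite{GKR09,CJ24}.) The shortcuts may run through $F$ many times. However, the signed number of uses of $F$ is an integer, and it is zero on a flow that avoids $F$. This is enough to keep the rate of crossings high, for every tree and every $F$.

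Finally, a large expected number of crossings could be concentrated on a few rare walks. We therefore cut the walk into windows of all dyadic lengths and take each window from an independent walk.

For the lower bounds, we encode a list of monotone DNF formulas as an instance in which $k$ is nearly the size of one formula. We then build formulas of size about $K$ with a hardness gap of about $K$. Here $K$ must exceed any given power of $\log n$, so we use a product of constant-size long codes in place of a single long code.

\section{Preliminary}

\paragraph{Notation and the LP.}
Graphs are simple, since parallel edges can be subdivided. Let $m=|E|$, and let logarithms be to base two. We write $\delta(X)$ for the set of edges leaving $X$, and we put $x(F)=\sum_{e\in F}x_e$ and $c(x)=\sum_e c_ex_e$. The standard LP, which can be solved in polynomial time, is
\begin{equation}\label{eq:lp}
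\min\ c(x)\quad\text{s.t.}\quad x(\delta(X))\ge k_i\ \ \ \forall i\in[q],\ \forall X:S_i\subseteq X\subseteq V\setminus T_i,\qquad x\in[0,1]^E .
\end{equation}

\paragraph{Fault-Demands.}
The following lemma replaces connectivity augmentation.

\begin{lemma}\label{lem:family}
There is a family of at most $q(2m+1)^{k-1}$ fault-demands, each supported by every feasible solution of \eqref{eq:lp}, such that any edge-set covering all of them is feasible for Group EC-SNDP.
\end{lemma}
\begin{proof}
Take an index $i$, a set $F$ of fewer than $k_i$ edges, and an orientation of $F$. Let $A$ be $S_i$ together with the tails, and let $B$ be $T_i$ together with the heads. Put $(A,B,F)$ in the family if $A\cap B=\emptyset$. For $A\subseteq X\subseteq V\setminus B$, a feasible $x$ has $x(\delta(X)\setminus F)\ge k_i-|F|\ge1$.

If $H$ is infeasible, then Menger's theorem gives $i$ and $X$ with $S_i\subseteq X\subseteq V\setminus T_i$ such that $F=H\cap\delta(X)$ has fewer than $k_i$ edges. Orient $F$ out of $X$. The resulting triple has $A\subseteq X\subseteq V\setminus B$, so it is in the family, and $H$ does not cover it.
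\end{proof}

\subsection{Probabilistic Tree-Embedding}

We use the distance-based embedding of Fakcharoenphol, Rao, and Talwar.

\begin{theorem}[\cite{FRT04}]\label{thm:frt}
Let $(V,d)$ be a metric on at most $n$ points in which the ratio of the largest to the smallest distance is $n^{O(1)}$. One can sample in polynomial time a rooted tree of height $O(\log n)$ with leaf set $V$, and a map $\map$ from its nodes to $V$ that fixes the leaves, with the following property. For all $u,v\in V$, the sum of $d(\map(a),\map(b))$ over the edges $ab$ of the tree path from $u$ to $v$ has expectation $O(\log n)\,d(u,v)$.
\end{theorem}

To get this form, let $\map$ send each node to any leaf below it. The diameter of a cluster in \cite{FRT04} is at most a constant times the length of the tree edges to its children.

\section{Algorithm}

We now describe the procedure of Theorem~\ref{thm:round}. Let $Z=c(x)$. If $Z=0$, we return the support of $x$. If $x(E)<1$, then no fault-demand is supported, and we return $\emptyset$. Assume from now on that $Z>0$ and $x(E)\ge1$.

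\paragraph{The Auxiliary Network.}
Let $E_0=\{e:x_e\ge1/(2m)\}$. The remaining edges have total $x$-value at most $1/2$. Give each $e\in E_0$ the length $c_e+Z/m$, which lies in $[Z/m,3mZ]$. Apply Theorem~\ref{thm:frt} to the shortest-path metric of each component of $(V,E_0)$, and let $\mathcal{T}$ be the resulting forest.

Let $\Gamma$ be the multigraph obtained by adding $E_0$ to $\mathcal{T}$. We call its vertices {\em nodes} and its edges {\em links}. For $e\in E_0$, let $\map(e)=e$. For a link $f=ab$ of $\mathcal{T}$, let $\map(f)$ be a fixed shortest path between $\map(a)$ and $\map(b)$, which may be a single vertex. By concatenation, $\map$ sends walks in $\Gamma$ to walks in $G$.

For $e\in E_0$, let $C_e$ be the cycle formed by $e$ and the tree path between its endpoints. Fix $h=O(\log n)$ such that every path in $\mathcal{T}$ has fewer than $h$ links. Define
\[
y_f=\sum_{e\in E_0:\ f\in C_e}x_e,\qquad Y=2\sum_f y_f,\qquad L=\lceil 12hY\rceil,\qquad N=nL .
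\]
Then $1\le Y\le2hm$. The lengths satisfy $\sum_e x_e(c_e+Z/m)\le2Z$, so Theorem~\ref{thm:frt} gives
\begin{equation}\label{eq:load}
\Exp\Big[\sum_f y_f\,c(\map(f))\Big]=O(\log n)\,Z .
\end{equation}

\paragraph{The Random Walk.}
Start at a node with probability proportional to the total $y$-value of its links. In each step, follow an incident link $f$ chosen with probability proportional to $y_f$. This walk is stationary: each step traverses a given link $f$ in a given direction with probability $y_f/Y$. Let $W$ be the image under $\map$ of the first $L$ steps. It is a walk in $G$ with at most $N$ edges, whose positions we number $1,2,\ldots$. The {\em window} $(i,j)$ of $W$ consists of its edges at positions in $(i2^j,(i+2)2^j]$.

\begin{algorithm}[H]
\caption{WalkRounding}\label{alg:walk}
\begin{algorithmic}[1]
\State Build $(\Gamma,\map,y)$ and set $H\gets\emptyset$.
\For{$j=0,\ldots,\lceil\log N\rceil$ and each integer $i$ with $0\le i<N/2^j$}
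\State Sample a new independent copy of $W$, and add its window $(i,j)$ to $H$.
\EndFor
\State \Return $H$.
\end{algorithmic}
\end{algorithm}

For Group EC-SNDP, we solve \eqref{eq:lp} and take the union of $\tau=\lceil\log(2q(2m+1)^{k-1})\rceil$ independent runs of Algorithm~\ref{alg:walk}. If the union is infeasible, we discard it and try again.

\section{Analysis: Crossings and $k$-Connectivity}

Fix a fault-demand $(A,B,F)$ supported by $x$. The vertices of $A\cup B$ are {\em terminals}; those in $A$ have {\em color} $0$ and those in $B$ have color $1$. Given a walk in $G$, the stretch between two consecutive visits to terminals is a {\em segment}. A segment is a {\em crossing} if its ends have different colors and it is not a single edge of $F$. Both endpoints of an edge of $F$ are terminals, so {\em a crossing contains no edge of $F$}. Distinct crossings occupy disjoint sets of positions. Let $\cro(\cdot)$ denote the number of crossings in a walk.

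The main lemma is proved in Sections~\ref{sec:energy} and~\ref{sec:rate}. We first derive our upper bounds from it.

\begin{lemma}[Crossings]\label{lem:cross}
For every outcome of $(\Gamma,\map,y)$, we have $\Exp[\cro(W)]\ge2$.
\end{lemma}

\begin{lemma}[Connectivity]\label{lem:conn}
The output of Algorithm~\ref{alg:walk} covers $(A,B,F)$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
Fix $(\Gamma,\map,y)$. Assign a crossing of $W$ to the window $(i,j)$ if its number of edges lies in $(2^{j-1},2^j]$ and its first position lies in $(i2^j,(i+1)2^j]$. The crossing is then contained in that window. Since crossings are disjoint, at most two are assigned to any window.

Let $p_{ij}$ be the probability that the window $(i,j)$ of $W$ contains a crossing. Then $\sum p_{ij}\ge\Exp[\cro(W)]/2\ge1$. The algorithm takes its windows from independent walks, so it buys no crossing with probability at most $\prod(1-p_{ij})\le\exp(-1)<1/2$.
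\end{proof}

\begin{lemma}[Cost]\label{lem:cost}
The output of Algorithm~\ref{alg:walk} has expected cost $O(\log^3 n)\,Z$.
\end{lemma}
\begin{proof}
Given the network, the expected cost of $W$, counted with multiplicity, is $(2L/Y)\sum_f y_f\,c(\map(f))$, and $2L/Y\le26h$. Each position lies in at most two windows for each of the $O(\log n)$ values of $j$. Now apply \eqref{eq:load}.
\end{proof}

Since $N$ is polynomial in $n$, Lemmas~\ref{lem:conn} and~\ref{lem:cost} prove Theorem~\ref{thm:round}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The union of $\tau$ runs misses a given member of the family in Lemma~\ref{lem:family} with probability at most $2^{-\tau}$. It is therefore feasible with probability at least $1/2$. Its expected cost is $O(\tau\log^3 n)\,c(x)$, where $\tau=O(k\log n+\log q)$. Feasibility is checked by maximum-flow computations, and conditioning on it at most doubles the expected cost.
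\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bulk}]
Solve the LP with the constraints $x(\delta(X)\setminus F_i)\ge1$ for $S_i\subseteq X\subseteq V\setminus T_i$. For each $i$, extend $(S_i,T_i)$ to a disjoint pair $(A,B)$ by placing each remaining endpoint of $F_i$ on one of the two sides, in all possible ways. This gives at most $q4^k$ supported fault-demands $(A,B,F_i)$. If $H\setminus F_i$ does not connect $S_i$ to $T_i$, then placing exactly the endpoints reachable from $S_i$ in $A$ gives one that $H$ does not cover. So the previous proof applies with $\tau=O(k+\log q)$.
\end{proof}

\subsection{Bounding the Energy}\label{sec:energy}

Fix $(\Gamma,\map,y)$. Call a link $f$ {\em touched} if $\map(f)$ contains a terminal, possibly as an endpoint. For a touched link oriented as $f=(u,v)$, let $a(f)$ and $b(f)$ be the colors of the first and last terminals on $\map(f)$.

For a node $v$, consider the infinite random walk started at $v$, which stays put if all links at $v$ have $y$-value zero. Let $\phi(v)$ be the probability that its image visits a terminal and that the first terminal visited has color $1$. If $\map(v)$ is a terminal, then $\phi(v)$ is its color. Define the {\em energy} of $f=(u,v)$ by
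\[
\en(f)=\begin{cases}
(\phi(v)-\phi(u))^2 & \text{if $f$ is untouched,}\\
(a(f)-\phi(u))^2+\cro(\map(f))+(\phi(v)-b(f))^2 & \text{if $f$ is touched.}
\end{cases}
\]
It does not depend on the orientation of $f$.

\begin{lemma}\label{lem:energy}
$\sum_f y_f\,\en(f)\ge 1/(8h)$.
\end{lemma}
\begin{proof}
For a walk $P$ in $G$, let $\omega(P)$ be the number of times it traverses an edge of $F$ from $A$ to $B$, minus the number of times it traverses one from $B$ to $A$. For an oriented link $f=(u,v)$, put
\[
\psi(f)=\phi(v)-\phi(u)-\omega(\map(f)).
\]
Reversing $f$ changes the sign of $\psi(f)$. Extend $\psi$ and $\en$ additively to walks in $\Gamma$. We claim that every walk $Q$ with at most $h$ links that is closed, or that goes from $A$ to $B$, satisfies
\begin{equation}\label{eq:short}
|\psi(Q)|\le2h\,\en(Q).
\end{equation}

If $f$ is untouched, then $\psi(f)=\phi(v)-\phi(u)$. If $f$ is touched, then $b(f)-a(f)$ is the sum of the color changes over the segments of $\map(f)$. The segments that are edges of $F$ contribute $\omega(\map(f))$, and the other nonzero contributions come from crossings. Hence
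\[
\psi(f)=(a(f)-\phi(u))+\sigma(f)+(\phi(v)-b(f))
\]
for an integer $\sigma(f)$ with $|\sigma(f)|\le\cro(\map(f))$. Summing along $Q$, we get $\psi(Q)=\sigma+t_1+\cdots+t_\ell$, where $\sigma$ is an integer, $\ell\le2h$, and $|\sigma|+\sum_i t_i^2\le\en(Q)$.

On the other hand, the $\phi$-terms in the definition of $\psi$ telescope along $Q$ to $0$ or $1$, so $\psi(Q)$ is an integer. Thus $t=\sum_i t_i$ is an integer, and $|t|\le t^2\le2h\sum_i t_i^2$ by Cauchy--Schwarz. This proves \eqref{eq:short}.

Since $x$ supports $(A,B,F)$, there is a flow $g$ of value $1/2$ from $A$ to $B$ in $E_0\setminus F$ under capacities $x$. Orient each edge $e$ so that $g_e\ge0$, and orient $C_e$ along $e$. As $g$ avoids $F$,
\[
\sum_{e=(u,v)} g_e\,\psi(e)=\sum_{e=(u,v)}g_e\,(\phi(v)-\phi(u))=\tfrac12 .
\]
The flow $g'=g-\sum_e g_eC_e$ is supported on $\mathcal{T}$. It has the same net outflow as $g$ at every node, and $|g'_f|\le y_f$ on every link. Since $\mathcal{T}$ is a forest, we can write $g'=\sum_P\lambda_PP$ over tree paths $P$ from $A$ to $B$, with $\lambda_P\ge0$ and $\sum_{P\ni f}\lambda_P=|g'_f|$. By linearity and \eqref{eq:short},
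\[
\tfrac12=\sum_P\lambda_P\psi(P)+\sum_e g_e\psi(C_e)
\le2h\Big(\sum_P\lambda_P\en(P)+\sum_e x_e\en(C_e)\Big)\le4h\sum_f y_f\,\en(f).\qedhere
\]
\end{proof}

\subsection{From Energy to Crossings}\label{sec:rate}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Conditioning on the first step from a node $v$ gives
\[
\sum_{f=(u,v)\text{ untouched}}y_f\,(\phi(v)-\phi(u))+\sum_{f=(u,v)\text{ touched}}y_f\,(\phi(v)-b(f))=0,
\]
where the sums run over the links oriented into $v$. Multiply by $\phi(v)-1/2$ and sum over $v$. The two orientations of an untouched link together contribute $y_f\en(f)$. For a touched oriented link, use the identity $(\phi-b)(\phi-\frac12)=(\phi-b)^2-\frac12|\phi-b|$, which holds for $b\in\{0,1\}$ and $\phi\in[0,1]$. Adding the crossings inside the links to both sides, we obtain
\begin{equation}\label{eq:dirichlet}
\sum_{f=(u,v)\text{ touched}}y_f\big(\cro(\map(f))+|\phi(v)-b(f)|\big)=2\sum_f y_f\,\en(f).
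\end{equation}
The left sum is over oriented links, and the right sum is over unoriented links.

Continue the stationary walk forever, and charge each crossing of its image to the step that contains its first edge. Suppose that a given step traverses the touched link $f=(u,v)$. It is charged the $\cro(\map(f))$ crossings inside $\map(f)$.

If $\map(v)$ is not a terminal, then one more segment begins in this step, at the last terminal of $\map(f)$. This segment ends almost surely, because the walk returns to $f$. It has $\map(v)$ as an inner vertex, so it is not an edge of $F$. By the Markov property, it is a crossing with probability $|\phi(v)-b(f)|$. If $\map(v)$ is a terminal, then $|\phi(v)-b(f)|=0$.

By stationarity, \eqref{eq:dirichlet} and Lemma~\ref{lem:energy}, the expected number of crossings charged to the first $L$ steps is at least
\[
\frac LY\cdot2\sum_f y_f\,\en(f)\ge12h\cdot\frac{2}{8h}=3 .
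\]
All but at most one of these crossings are contained in $W$.
\end{proof}

\section{Lower Bounds}

Both lower bounds pass through the following problem. We are given Boolean variables with non-negative costs and monotone DNF formulas $\Phi_1,\ldots,\Phi_q$. We want an assignment that satisfies all the formulas and minimizes the total cost of the true variables. This is a form of the collective minimum monotone satisfying assignment problem \cite{Hir22}. A formula is {\em read-once} if no variable occurs in it twice.

\subsection{From Formulas to Networks}

Our gadget combines known devices: one path for each accepting configuration \cite{And04}, padding paths \cite{KKL04,CLNV14,CGL15}, and trees that keep the amount of padding small, which \cite{LCLZ22} used for directed graphs.

\begin{lemma}\label{lem:gadget}
Let $\Phi_1,\ldots,\Phi_q$, with $q\ge2$, be read-once monotone DNF formulas over a set $\Xi$ of variables, each having $t$ terms of $r$ variables. One can construct in polynomial time an instance of $k$-EC-GST with $q$ groups, $n=O(q|\Xi|)$ and $k=1+tr(4\lceil\log q\rceil+2)$, whose optimum is the minimum cost of a satisfying assignment. Its LP value is at most $c(\Xi)/t$.
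\end{lemma}
\begin{proof}
Let $d=\lceil\log q\rceil$. For each variable $\xi$, take two complete binary trees of depth $d$, and join their top vertices by an edge $e_\xi$ of cost $c(\xi)$. All other edges will have cost zero. Name $q$ of the leaves of the first tree $\xi^-_1,\ldots,\xi^-_q$, and $q$ of the leaves of the second $\xi^+_1,\ldots,\xi^+_q$.

For each $i$, add vertices $p_i$ and $t_i$. For each term $\alpha_1\wedge\cdots\wedge\alpha_r$ of $\Phi_i$, join $p_i$ to $(\alpha_1)^-_i$, join $(\alpha_j)^+_i$ to $(\alpha_{j+1})^-_i$ for $j<r$, and join $(\alpha_r)^+_i$ to $t_i$. Add a root $o$ adjacent to every $p_i$ and every tree vertex. Finally, attach two new pendant vertices to each internal tree vertex, and one to each leaf.

Let $X_i$ consist of $p_i$, $t_i$, and the vertices on the path from $\xi^-_i$ to $\xi^+_i$ through the two trees, for each $\xi$ in $\Phi_i$. Since $\Phi_i$ is read-once, $G[X_i]$ is a union of $t$ internally disjoint paths from $p_i$ to $t_i$. Each path corresponds to a term and contains the edges $e_\xi$ of that term. Let the group $T_i$ consist of $t_i$ and the pendant vertices attached to $X_i$. Then $|T_i|=1+2tr(2d+1)=k$.

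Consider a tree vertex $v\in X_i$. Its neighbors outside $X_i\cup T_i$ are $o$ and, if $v$ is internal, one child $v'$. So it has as many of these neighbors as it has pendant vertices. Extend the paths $o,v$ and $o,v',v$ to the pendant vertices of $v$. Over all $v$, this gives $k-1$ edge-disjoint paths of cost zero from $o$ to $T_i$, which avoid $op_i$ and the edges of $G[X_i]$.

Given a satisfying assignment, buy all edges of the construction except the $e_\xi$ with $\xi$ false. A true term of $\Phi_i$, together with $op_i$, supplies the $k$-th path. Similarly, setting $x_{e_\xi}=1/t$ for all $\xi$ and $x_e=1$ elsewhere lets us split the $k$-th unit of flow over the $t$ terms. This gives the bound on the LP.

Conversely, given a subgraph $H$, set $\xi$ true if $e_\xi\in H$. Suppose that $\Phi_i$ is false. Then the component $U$ of $t_i$ in $H[X_i]$ does not contain $p_i$. The edges of $H$ leaving $U\cup T_i$ are of two kinds: edges from a tree vertex of $U$ to a neighbor outside $X_i\cup T_i$, and pendant edges at a tree vertex of $X_i\setminus U$. So each tree vertex of $X_i$ accounts for at most as many edges as it has pendant vertices. The total is at most $k-1$, and $H$ is infeasible.
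\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $t\ge2$ be a power of two and $r=1+\log t$. Take $tr$ variables of unit cost and $q=tr+1$ independent formulas, each given by a uniformly random partition of the variables into $t$ terms of size $r$. An assignment of cost at most $tr/2$ satisfies one such formula with probability at most $t2^{-r}=1/2$. Since $2^{tr}2^{-q}<1$, there is an outcome in which no such assignment satisfies all of them. Lemma~\ref{lem:gadget} gives an instance with optimum above $tr/2$, LP value at most $r$, and $k=\Theta(t\log^2 t)$.
\end{proof}

\subsection{The Hardness Reduction}

A {\em unique game} over an alphabet $\Sigma$ is a distribution on triples $(u,v,\pi)$, where $u$ and $v$ lie on the two sides of a bipartite graph and $\pi$ is a permutation of $\Sigma$. Its value is the maximum over labelings $\sigma$ of $\Pr[\pi(\sigma(u))=\sigma(v)]$. We use two published results. The first follows from the 2-to-2 Games Theorem, which even allows $1/2-\gamma$ in place of $1/3$; we do not need the Unique Games Conjecture.

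\begin{theorem}[\cite{KMS17,DKKMS18,KMS23}; see also \cite{BK22}]\label{thm:ug}
For every $\gamma>0$ there is an alphabet $\Sigma$ for which it is $\NP$-hard to distinguish unique games of value at least $1/3$ from those of value at most $\gamma$.
\end{theorem}

\begin{theorem}[\cite{DS14}]\label{thm:rep}
If a projection game, in particular a unique game, has value at most $\gamma$, then its $\ell$-fold parallel repetition has value at most $(4\gamma)^{\ell/4}$.
\end{theorem}

\paragraph{Parameters.}
Let $\eta=\eps/5$. Choose in turn an even integer $r\ge2+8/\eta$, an integer $R\ge(12r)^{4r/\eta}$, and $\gamma>0$ with
\begin{equation}\label{eq:gamma}
(4\gamma)^{\eta/8}\le\tfrac12R^{-3-\log R}.
\end{equation}
Put $\rho=1/(4r)$, and take $\Sigma$ from Theorem~\ref{thm:ug}. All of these are constants. Let $\mathcal{G}$ be a unique game over $\Sigma$ of size $\nu$. Let $s\ge1$ be an integer to be chosen later, and put $K=R^s$.

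\paragraph{Variables.}
Let $I=[s]\times\Sigma$, and call $\{i\}\times\Sigma$ its $i$-th {\em row}. Let $\Omega=\mathbb{Z}_R^I$. For $w\in\Omega$ and $b\in\mathbb{Z}_R^s$, define the {\em shift} $w+b$ by $(w+b)(i,a)=w(i,a)+b_i$.

Write $(\bu,\bv,\bpi)$ for $s$ independent samples from $\mathcal{G}$. We regard $\bpi$ as the permutation $(i,a)\mapsto(i,\pi_i(a))$ of $I$, so that $(w+b)\circ\bpi=w\circ\bpi+b$. For each $\bu$ and $w\in\Omega$, create a variable $\xi(\bu,w)$ of cost $\Pr[\bu]/|\Omega|$. The costs sum to one.

\paragraph{The Test.}
A {\em test} is the following random formula, a variant of the noisy long-code test of \cite{KKMO07}.
\begin{enumerate}
\item Sample $\bv$. Conditioned on $\bv$, sample $(\bu_1,\bpi_1),\ldots,(\bu_r,\bpi_r)$ independently.
\item Sample $w\in\Omega$ uniformly. Form $w_1,\ldots,w_r$ independently, each by keeping every entry of $w$ with probability $\rho$ and resampling it uniformly otherwise.
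\item Output $\displaystyle\bigvee_{b\in\mathbb{Z}_R^s}\ \bigwedge_{j=1}^r\xi(\bu_j,\,w_j\circ\bpi_j+b)$.
\end{enumerate}

\begin{lemma}[Completeness]\label{lem:yes}
If $\mathcal{G}$ has value at least $1/3$, then some assignment of cost $1/K$ satisfies the test with probability at least $K^{-\eta/4}$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an optimal labeling. Set $\xi(\bu,w)$ true if $w(i,\sigma(u_i))=0$ for all $i\in[s]$. This costs $1/K$. By convexity, $\sigma$ satisfies all $rs$ constraints sampled in Step~1 with probability at least $3^{-rs}$. Independently, every $w_j$ keeps all the entries $(i,\sigma(v_i))$ with probability $\rho^{rs}$. If both events occur, then the term with $b_i=-w(i,\sigma(v_i))$ is true. Finally, $(\rho/3)^{rs}=(12r)^{-rs}\ge K^{-\eta/4}$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:no}
If $\mathcal{G}$ has value at most $\gamma$, then every assignment of cost at most $K^{-2\eta}$ satisfies the test with probability at most $(r+2)K^{-\eta}$.
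\end{lemma}

We prove Lemma~\ref{lem:no} in Section~\ref{sec:sound}, after completing the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We may assume that $\nu$ is large, and we will take $s\ge2\log\log\nu$. There are $n_0\le\nu^{O(s)}$ variables. Put $q=n_0+3$ and $M=\lceil K^{\eta/2}\rceil$. Since $K^{\eta/4}\ge2^s$ and $\log q=O(s\log\nu)$, we have $K^{\eta/4}\ge\ln(8q)$. Sample $q$ independent formulas, each the disjunction of $M$ independent tests.

If $\mathcal{G}$ has value at least $1/3$, then the assignment of Lemma~\ref{lem:yes} satisfies all the formulas, except with probability $q\exp(-MK^{-\eta/4})\le1/8$. If $\mathcal{G}$ has value at most $\gamma$, then a fixed assignment of cost at most $K^{-2\eta}$ satisfies one formula with probability at most $M(r+2)K^{-\eta}\le1/2$. So, except with probability $2^{n_0}2^{-q}=1/8$, no such assignment satisfies all of them.

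Next we make the formulas read-once. Replace each variable by $Mr$ copies of the same cost, indexed by $[M]\times[r]$. In each formula, use copy $(i,j)$ in the $j$-th position of the terms of the $i$-th test. Different shifts $b$ give different variables in a given position, so the formulas become read-once. The optimum does not decrease, since we can set an original variable true whenever one of its copies is true. It grows by a factor of at most $Mr$.

Apply Lemma~\ref{lem:gadget} with $t=MK$. The resulting instance has $q\le n\le\nu^{O(s)}$ and $k=O(MKr\log q)\le K^{1+\eta}$. With probability at least $7/8$, its optimum is at most $Mr/K\le K^{\eta-1}$ in the first case, and above $K^{-2\eta}$ in the second. Since $k^{1-\eps}\le K^{1-4\eta}$, the gap is at least
\[
K^{1-3\eta}\ge k^{1-\eps}K^\eta\ge k^{1-\eps}\,2^s .
\]
We have $\log n=O(s\log\nu)$. For $s=\lceil(C+2)\log\log\nu\rceil$, the ratio $2^s/\log^C n$ tends to infinity, and the reduction takes time $\nu^{O(\log\log\nu)}$. For $s=\lceil\log^{2/\eps}\nu\rceil$, we have $\log^{1-\eps}n=o(s)$, and the reduction takes quasi-polynomial time. In either case, an algorithm with the stated ratio would solve the problem of Theorem~\ref{thm:ug} with bounded error.
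\end{proof}

\subsection{Soundness of the Test}\label{sec:sound}

All norms below are taken under the uniform probability measure. For $j\in I$, let $\opE_j$ average a function on $\Omega$ over coordinate $j$, and let $\opL_j=\mathrm{Id}-\opE_j$. For $J\subseteq I$, define
\[
\opL_J=\prod_{j\in J}\opL_j,\qquad \opT_\lambda=\prod_{j\in I}(\opE_j+\lambda\opL_j),\qquad \opD_J=\opL_J\opT_{1/4}.
\]
For $z\in\mathbb{Z}_R^J$, let $f_{J\to z}$ be $f$ with the coordinates in $J$ fixed to $z$. The following inequality is a form of global hypercontractivity \cite{KLLM24,KLM23}. We include a proof for completeness.

\begin{lemma}\label{lem:hyper}
Every $f:\Omega\to\mathbb{R}$ satisfies $\|\opT_{1/r}f\|_r^r\le\sum_{J\subseteq I}\Exp_z\|(\opL_Jf)_{J\to z}\|_2^r$.
\end{lemma}
\begin{proof}
Let $a$ be a vector in a Euclidean space, and let $X$ be a random vector of mean zero. Expand $\|a+\lambda X\|^r=(\|a\|^2+2\lambda\langle a,X\rangle+\lambda^2\|X\|^2)^{r/2}$ in powers of $\lambda$. The linear term has mean zero. For $i\ge2$, the coefficient of $\lambda^i$ is at most
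\[
\binom ri\|a\|^{r-i}\|X\|^i\le\binom ri\big(\|a\|^{r-2}\|X\|^2+\|X\|^r\big).
\]
Since $\sum_{i\ge2}\binom ri r^{-i}\le1$, we obtain
\begin{equation}\label{eq:onedim}
\Exp\|a+X/r\|^r\le\|a\|^r+\|a\|^{r-2}\Exp\|X\|^2+\Exp\|X\|^r\le\big(\Exp\|a+X\|^2\big)^{r/2}+\Exp\|X\|^r .
\end{equation}

We now use induction on the number of coordinates; the case of none is trivial. Fix a coordinate $j$, and let $f'=(\opE_j+\opL_j/r)f$. Applying the induction hypothesis for each value $z_j$ of this coordinate gives
\[
\|\opT_{1/r}f\|_r^r\le\sum_{J\not\ni j}\Exp_z\Exp_{z_j}\|(\opL_Jf')_{J\to z,\,j\to z_j}\|_2^r .
\]
For fixed $J$ and $z$, regard $(\opL_Jf)_{J\to z,\,j\to z_j}$ as a random vector $a+X$ determined by $z_j$, with mean $a$. The corresponding vector for $f'$ is $a+X/r$. The two terms on the right of \eqref{eq:onedim} are those of $J$ and $J\cup\{j\}$ in the claimed bound.
\end{proof}

We need three consequences for functions $g:\Omega\to[0,1]$. In the orthogonal Efron--Stein decomposition $g=\sum_{J'}g^{=J'}$, we have $\opD_Jg=\sum_{J'\supseteq J}4^{-|J'|}g^{=J'}$. Therefore
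\begin{equation}\label{eq:sum}
\sum_J\|\opD_Jg\|_2^2=\sum_{J'}8^{-|J'|}\|g^{=J'}\|_2^2\le1 .
\end{equation}
Since $\opT_\rho=\opT_{1/r}\opT_{1/4}$, Lemma~\ref{lem:hyper} and \eqref{eq:sum} give
\begin{equation}\label{eq:max}
\|\opT_\rho g\|_r^r\le\max_{J,z}\|(\opD_Jg)_{J\to z}\|_2^{r-2}.
\end{equation}
Finally, $\opD_J$ equals $4^{-|J|}\opL_J$ times a contraction acting on the coordinates outside $J$, and $(\opL_Jg)_{J\to z}$ is a signed sum of $2^{|J|}$ averages of functions $g_{J\to z'}$. As $g^2\le g$, it follows that
\begin{equation}\label{eq:restrict}
\|(\opD_Jg)_{J\to z}\|_2^2\le4^{-|J|}\max_{z'}\Exp[g_{J\to z'}].
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:no}]
Fix an assignment of cost at most $K^{-2\eta}$. Call $(\bu,w)$ {\em crowded} if $\xi(\bu,w+b)$ is true for more than a $K^{-\eta}$ fraction of the shifts $b$. This property is invariant under shifting $w$. By Markov's inequality, each pair $(\bu_j,w_j\circ\bpi_j)$ in the test is crowded with probability at most $K^{-\eta}$. So setting all crowded variables false lowers the success probability by at most $rK^{-\eta}$. It remains to show that the modified assignment succeeds with probability at most $2/K$.

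Let $f_\bu(w)\in\{0,1\}$ be the modified value of $\xi(\bu,w)$, and let $g_\bv(w)=\Exp[f_\bu(w\circ\bpi)\mid\bv]$. Then
\begin{equation}\label{eq:sparse}
\Exp_b[g_\bv(w+b)]\le K^{-\eta}\qquad\text{for all $\bv$ and $w$.}
\end{equation}
Given $\bv$ and $w$, the term of the test indexed by $b$ is true with probability $(\opT_\rho g_\bv(w+b))^r$. Thus, given $\bv$, the test succeeds with probability at most $K\|\opT_\rho g_\bv\|_r^r$.

Put $\theta=K^{-1-\log R}$. Call $\bv$ {\em structured} if there is a set $J$ that meets more than $\eta s/2$ rows and has $|J|<\log K$ and $\|\opD_Jg_\bv\|_2^2\ge\theta$.

\medskip\noindent{\bf Unstructured $\bv$.}
We claim that $\|(\opD_Jg_\bv)_{J\to z}\|_2^2\le K^{-\eta/2}$ for all $J$ and $z$.
\begin{itemize}
\item Suppose that $J$ meets $\ell\le\eta s/2$ rows. The shifts that vanish on these rows form an $R^{-\ell}$ fraction of all shifts, and they preserve the uniform distribution on $\{w:w|_J=z'\}$. Averaging over them and using \eqref{eq:sparse} gives $\Exp[(g_\bv)_{J\to z'}]\le R^\ell K^{-\eta}\le K^{-\eta/2}$. Now apply \eqref{eq:restrict}.
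\item If $|J|\ge\log K$, then \eqref{eq:restrict} gives the bound $K^{-2}$.
\item Otherwise, $\|(\opD_Jg_\bv)_{J\to z}\|_2^2\le R^{|J|}\|\opD_Jg_\bv\|_2^2\le K^{\log R}\theta=1/K$.
\end{itemize}
By \eqref{eq:max}, the test succeeds for such a $\bv$ with probability at most $K\cdot K^{-\eta(r-2)/4}\le1/K$.

\medskip\noindent{\bf Structured $\bv$.}
Let $p$ be the probability that $\bv$ is structured. We define a randomized strategy for $s$ parallel copies of $\mathcal{G}$. On question $\bv$, the player takes a witnessing set $J$ if there is one, and $\emptyset$ otherwise. On question $\bu$, the player takes each set $J'$ with probability $\|\opD_{J'}f_\bu\|_2^2$, and $\emptyset$ with any remaining probability. This is possible by \eqref{eq:sum}. In each row met by the chosen set, the player answers with a uniformly random label from that row of the set. The other answers are arbitrary.

For structured $\bv$, convexity gives
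\[
\Exp\big[\|\opD_{\bpi^{-1}(J)}f_\bu\|_2^2\ \big|\ \bv\big]\ge\|\opD_Jg_\bv\|_2^2\ge\theta .
\]
So, with probability at least $p\theta$, the question $\bv$ is structured and $J'=\bpi^{-1}(J)$. In that event the players win in all rows met by $J$ with probability $\prod_i|J_i|^{-1}\ge2^{-|J|}\ge1/K$, where the $J_i$ are the nonempty rows of $J$. Hence they win at least $\ell=\lceil\eta s/2\rceil$ copies with probability at least $p\theta/K$.

For a fixed set of $\ell$ copies, fixing the players' randomness and the questions in the other copies leaves a strategy for the $\ell$-fold repetition. Theorem~\ref{thm:rep} and a union bound over these sets therefore give $p\theta/K\le2^s(4\gamma)^{\eta s/8}$. By \eqref{eq:gamma}, the right side is at most $K^{-3-\log R}$. Hence $p\le1/K$, and the two cases together contribute at most $2/K$.
\end{proof}

\section{Conclusion and Open Problems}

For polynomially many demand-pairs, Group EC-SNDP can be approximated within $O(k\log^4 n)$. Under a standard complexity assumption it cannot be approximated within $k^{1-\eps}\polylog(n)$, and the worst-case integrality gap of its LP is $k$ up to polylogarithmic factors.

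We do not claim that the logarithmic factors are optimal. The $\log^3 n$ in Theorem~\ref{thm:round} is the product of the distortion of the tree, its height, and the number of window lengths. It would be interesting to know whether the recent methods for $k=1$ \cite{HY26,BN26} can remove one of these factors. Our hardness reduction is randomized and slightly super-polynomial, and we leave open whether the first bound of Theorem~\ref{thm:hard} holds assuming only $\mathsf{P}\ne\NP$.

\end{document}
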